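\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sv}{\mathsf v}
\newcommand{\sq}{\mathsf q}
\newcommand{\sT}{\mathsf T}
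\newcommand{\sM}{\mathsf M}
\newcommand{\sZ}{\mathsf Z}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title[Hydrodynamic limit of a bubbly liquid]{Derivation of the compressible Euler equations from an incompressible liquid with gas bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 3D free-boundary Navier-Stokes equations, with surface tension, for an incompressible liquid containing many gas bubbles. The bubbles occupy a volume fraction of order one and are free to move and deform. We prove that, in the hyperbolic scaling limit and for well-prepared, locally periodic data, the mixture obeys the compressible Euler equations with Wood's speed of sound. The limit flow need not be small. The result holds for as long as this flow is smooth and the bubbles it carries are stable and separated. The proof uses the free surfaces of the bubbles to control the pressure, uniformly in their number.
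\end{abstract}

\maketitle

\section{Introduction}
A liquid of unit density, governed by the Navier-Stokes equations
\begin{equation}\label{NS}
u_t+u\cdot\nabla u=\dv(2\mu\DD u-pI),\qquad \dv u=0,
\end{equation}
surrounds a family of gas bubbles $B_k(t)$. Each surface $\p B_k(t)$ moves with the liquid, and on it
\begin{equation}\label{BC}
(2\mu\DD u-pI)n=\big(\sigma H-G_k(|B_k|)\big)n .
\end{equation}
Here $\mu,\sigma>0$, $\DD u$ is the symmetric gradient, $n$ is the normal pointing into the liquid, $H$ is the sum of the principal curvatures (positive for a ball), and $G_k$ gives the gas pressure in terms of the volume.

Since Mallock~\cite{Ma} and Wood~\cite{W}, such a mixture has been described on large scales as one compressible inviscid fluid. For identical bubbles of radius $R$, with gas pressure $p_g$, polytropic exponent $\gamma$, and volume fraction $\alpha$, its speed of sound is given by
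\begin{equation}\label{wood}
c_s^2=\frac{\gamma p_g-2\sigma/(3R)}{\alpha(1-\alpha)} .
\end{equation}
This is the homogeneous equilibrium model, the basic model of bubbly flow; see \cite{vW} and \cite[Chapter~6]{Br}. It is obtained by postulating that the bubbles remain round, travel with the liquid, and are in equilibrium with the local pressure. To our knowledge, it has not been derived from the free-boundary problem.

In this paper we give such a derivation, for flows of large amplitude and any $\alpha\in(0,1)$. The parameters of \eqref{NS}--\eqref{BC} are fixed, and the mixture is observed over lengths and times of order $1/\eps$. We prove that the problem, which then has about $\eps^{-3}$ free surfaces, has a strong solution on this time scale and that the solution converges with rate $\eps$. We assume that the initial arrangement of the bubbles is locally periodic and that the data are well prepared. Random arrangements, initial layers, and shocks are not treated.

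Our starting point is an observation of Ingimarson, Kukavica, and O\.za\'nski~\cite{IKO}, who used one vacuum bubble to stabilize a fluid-elastic system. They noted that the stress condition on the bubble controls the pressure itself, including its average, by the velocity. We apply this at every bubble. As each point of the liquid is near a free surface, the pressure estimate becomes independent of the size of the domain (Lemma~\ref{Lp}). Equivalently, the divergence has a uniformly bounded right inverse, which explains why the incompressibility constraint disappears in the limit.

The derivation of averaged equations for two-phase flows has a long history. Caflisch, Miksis, Papanicolaou, and Ting formally obtained a nonlinear model for dilute bubbles~\cite{CMPT1} and a linearized one at finite volume fraction~\cite{CMPT2}. For linear acoustics with fixed, dilute bubbles, effective equations were justified in \cite{AZ,MS}. The closest nonlinear result is due to Hillairet, Mathis, and Seguin~\cite{HMS}, who derived a bubbly flow model in one dimension, with a compressible carrier fluid; see also~\cite{BHi}. In three dimensions, a multi-fluid system was obtained in \cite{BHu} from density oscillations of a single compressible fluid, with no free surfaces. Models with a fixed number of bubbles of constrained shape were studied in \cite{BG1,BG2,LH}, and single bubbles in \cite{LW,LS}.

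\section{The model}\label{Smodel}
Let $1/\eps\in\mathbb N$, and fix $m\in\mathbb N$. The bubbles are indexed by $k=(\lambda,j)$, where $\lambda\in(\ZZ/\eps^{-1}\ZZ)^3$ labels a cell and $j\in\{1,\dots,m\}$ labels a bubble in the cell. We take $G_k(V)=G_j(V)=\kappa_jV^{-\gamma}$, where $\kappa_j>0$ and $\gamma\ge1$. After multiplying lengths and times by $\eps$, the liquid occupies $\Omega(t)=\TT^3\setminus\bigcup_k\overline{B_k(t)}$, where $\TT^3=\RR^3/\ZZ^3$, and
\begin{equation}\label{sys}
\begin{aligned}
&u_t+u\cdot\nabla u=\dv(2\eps\mu\DD u-pI),\qquad \dv u=0 &&\text{in }\Omega(t),\\
&(2\eps\mu\DD u-pI)n=\big(\eps\sigma H-G_k(\eps^{-3}|B_k|)\big)n&&\text{on }\Gamma_k(t)=\p B_k(t),\\
&\text{the normal velocity of $\Gamma_k(t)$ is }u\cdot n .
\end{aligned}
\end{equation}
We write $\Gamma_k(t)=\{x_k(t)+\eps r_k(t,\omega)\omega:\omega\in\mathbb S^2\}$, with smooth reference curves $x_k$. A solution is \emph{strong} if
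\[
r_k\in L^2_tH^{7/2}\cap H^1_tH^{5/2}\cap H^2_tH^{1/2},\qquad
\|u\|_{H^3(\Omega(t))}+\|u_t\|_{H^1(\Omega(t))}+\|p\|_{H^2(\Omega(t))}\in L^2_t .
\]
Uniqueness is understood in this class, for given reference curves. Data are \emph{compatible} if $\dv u=0$ and the tangential part $(\DD u\,n)_{\tan}$ vanishes on every $\Gamma_k$.

Next, we describe the limit. A round bubble of type $j$ and volume $V$ is in equilibrium at the liquid pressure $G_j(V)-2\sigma(4\pi/(3V))^{1/3}$. This function of $V$ decreases from $+\infty$ to a negative minimum, the Blake threshold. Denote by $\cV_j(p)$ the inverse of the decreasing branch and by $\cR_j(p)$ the corresponding radius. Let $p_B<0$ be the largest of the $m$ thresholds, and set $\cV=\sum_j\cV_j$. Thus $\cV_j'<0$ on $(p_B,\infty)$. With $D_t=\p_t+\bar u\cdot\nabla$, the limit system is
\begin{equation}\label{euler}
\rho_t+\dv(\rho\bar u)=0,\qquad N_t+\dv(N\bar u)=0,\qquad \rho D_t\bar u+\nabla\bar p=0,\qquad \rho=1-N\cV(\bar p),
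\end{equation}
where $N$ is the number density of the cells and $\rho=1-\alpha$ is the density of the mixture. Given the second equation, the first is equivalent to
\begin{equation}\label{mass}
N\,D_t\cV(\bar p)=\dv\bar u .
\end{equation}
Hence \eqref{euler} is symmetric hyperbolic in $(\bar p,\bar u,N/\rho)$, with $c_s^{-2}=-\rho N\cV'(\bar p)$. For $m=1$ this is~\eqref{wood}.

The arrangement of the bubbles is described by diffeomorphisms $\bar A(t,\cdot)$ of $\TT^3$, with $\bar A-x$ periodic, such that
\[
D_t\bar A=0,\qquad N=\det\nabla\bar A ,
\]
and by vectors $b_1=0$ and $b_2(t,x),\dots,b_m(t,x)\in\RR^3$. Cell $\lambda$ is located at $X(t,\eps\lambda)$, where $X=\bar A^{-1}$. Near $x$, the cells form the lattice $\mathcal L=(\nabla\bar A)^{-1}\ZZ^3$ on the scale $\eps$. We require, for all $x$, that
\begin{equation}\label{sep}
\bar p>p_B,\quad\text{and the closed balls }\overline B\big(b_j+z,\cR_j(\bar p)\big),\ z\in\mathcal L,\ 1\le j\le m,\text{ are pairwise disjoint.}
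\end{equation}
Let $Y$ be the complement of these balls in $\RR^3/\mathcal L$, with boundary spheres $S_j$. For $j\geq2$, the vectors $b_j$ solve the ordinary differential equations $D_tb_j=e_j$. Here $e_1=0$, and $e_2,\dots,e_m$ are determined, along with $\sv(z)$ and $\sq(z)$, by the cell problem
\begin{equation}\label{cell}
\begin{aligned}
&\dv_z\sT=D_t\bar u+\nabla\bar p,\quad \dv_z\sv=-\dv\bar u\quad\text{in }Y,\qquad \sT=2\mu(\DD_z\sv+\DD\bar u)-\sq I,\\
&(\sv+z\cdot\nabla\bar u-e_j)\cdot n=D_t\cR_j(\bar p),\quad(\sT n)_{\tan}=0\quad\text{on }S_j,\qquad
\int_{S_j}\sT n=\cV_j(\bar p)\nabla\bar p\quad(j\ge2).
\end{aligned}
\end{equation}
We show in Section~\ref{Sapp} that the $e_j$ are smooth functions of $(t,x,b)$. They do not affect \eqref{euler}, and they are not needed when $m=1$.

Fix smooth initial values of $\bar u,\bar p,\bar A,b_j$ satisfying \eqref{sep}. Let $T^*$ be the maximal time for which the solution is smooth and satisfies \eqref{sep}. By the local theory for symmetric hyperbolic systems~\cite{Mj}, $T^*>0$. Our main result reads as follows.

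\begin{theorem}\label{T}
Let $T<T^*$. There exist $C,\eps_0>0$ and, for $\eps\le\eps_0$, smooth compatible initial data for which \eqref{sys} has a unique strong solution on $[0,T]$. For all $t\in[0,T]$, $k=(\lambda,j)$, and $\phi\in W^{1,\infty}(\TT^3)$, it satisfies
\begin{align}
\|u-\bar u\|_{L^\infty(\Omega(t))}+\|p-\bar p\|_{L^6(\Omega(t))}&\le C\eps,\label{T1}\\
|x_k(t)-X(t,\eps\lambda)|+\big\|r_k(t)-\cR_j(\bar p(t,x_k(t)))\big\|_{C^1(\mathbb S^2)}&\le C\eps,\label{T2}\\
\Big|\int_{\Omega(t)}\phi-\int_{\TT^3}\rho\,\phi\Big|&\le C\eps\|\phi\|_{W^{1,\infty}} .\label{T3}
\end{align}
The same holds for every family of smooth compatible data which differ from these by $O(\eps^i)$ in $C^i$, for all $i$.
\end{theorem}

The data are given by the expansion \eqref{ansatz} below, and we show that the solution agrees with this expansion to all orders. Every $\alpha\in(0,1)$ is covered. Indeed, we may choose finitely many disjoint closed balls of total volume $\alpha$ in $\TT^3$ and then select the $\kappa_j$ so that all of them are in equilibrium at one positive pressure. The initial velocity $\bar u$ is arbitrary.

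There are two main difficulties. The first is that the local theory for the free-boundary problem has to be uniform in the number of bubbles. This is where the pressure estimate enters. The second is that the local theory only reaches times of order $\eps$ in \eqref{sys}, so that iterating it costs a factor $e^{C/\eps}$. Moreover, the energy of a bubble does not control its position, while a shift by a fraction of its radius changes $\nabla u$ by order one. We deal with these neutral modes by a special test function, see \eqref{psi} and Remark~\ref{Rem}.

\section{Sketch of the proof of Theorem~\ref{T}}\label{Ssketch}
Unless stated otherwise, we return to the units of \eqref{NS}--\eqref{BC}. Thus the bubbles have size of order one, they lie in $\TT_\eps=(\RR/\eps^{-1}\ZZ)^3$, and $0\le t\le T/\eps$.\medskip

\noindent\texttt{Step 1.} We construct an approximate solution $(U,P,\Gamma^a_k)$ whose error is smaller than every power of $\eps$ (Proposition~\ref{Papp}).\medskip

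The equations \eqref{euler} arise as the solvability conditions of the cell problem. The use of a long expansion to offset negative powers of $\eps$ follows Caflisch's treatment of the Boltzmann equation~\cite{C}, and the transported phase in \eqref{ansatz} goes back to~\cite{MPP}. We measure the distance to the approximate solution by
\begin{equation}\label{defN}
\cN^2=\|u-U\|_{H^2(\Omega(t))}^2+\sum_k\|r_k-r_k^a\|_{H^3(\mathbb S^2)}^2,\qquad
\cN_0^2=\|u-U\|_{L^2(\Omega(t))}^2+\sum_k\|r_k-r_k^a\|_{L^2(\mathbb S^2)}^2 .
\end{equation}

\noindent\texttt{Step 2.} We show that if $\cN(t_0)\le\eps^M$, then the solution continues for a time $\tau$ independent of $\eps$, and $\cN(t_1)\le\frac12\eps^M+C\cN_0(t_1)$ for some $t_1\in[t_0+\tau/2,t_0+\tau]$ (Proposition~\ref{Ploc}).\medskip

This relies on the uniform Stokes estimates of Section~\ref{Spre}.\medskip

\noindent\texttt{Step 3.} We prove an energy inequality whose growth rate is of order $\eps$. It gives $\cN_0\les\eps^{M+1/2}$ for as long as the bounds of Step~2 hold, provided $M\ge10$ (Proposition~\ref{Plong}).\medskip

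\noindent\texttt{Step 4.} We alternate between Steps~2 and~3 to reach the time $T/\eps$ (Section~\ref{Siter}).

\section{Preliminaries}\label{Spre}
A function is $O(\eps^i)$ if it and each of its derivatives are bounded by a constant times $\eps^i$, uniformly in $k$. It is $O(\eps^\infty)$ if this holds for all $i$. Constants never depend on $\eps$.

We call a family of balls in $\TT_\eps$ \emph{$K$-regular} if the radii lie in $[1/K,K]$, the mutual distances are at least $1/K$, and every point is within distance $K$ of a ball. In this section, $\cO$ is the complement of such a family, $\Sigma=\bigcup\Sigma_k$ is its boundary, and $\nu$ is the normal pointing into $\cO$. The \emph{collar} of $\Sigma_k$ is the adjacent shell in $\cO$ of width $1/(3K)$. We write $\|\cdot\|$ and $\|\cdot\|_s$ for the norms in $L^2$ and $H^s$ of the liquid domain, and $H^{-1}$ for the dual of $H^1(\cO)$. We also set $L=1-\Delta_\Sigma$ and $|\zeta|_s=\|L^{s/2}\zeta\|_{L^2(\Sigma)}$. The spaces $L^2_{\rm s}$ and $H^1_{\rm s}$ consist of divergence-free fields, with no boundary condition.

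Extend functions from each collar into the ball by an operator which reproduces affine functions. By the Poincar\'e and Korn inequalities in the collars, this extension is bounded for the seminorms $\|\nabla v\|$ and $\|\DD v\|$, as well as in the Sobolev norms; see~\cite{OSY}. Therefore the Sobolev, trace, product, and interpolation inequalities hold uniformly, and so does
\begin{equation}\label{korn}
\|\nabla v\|\les\|\DD v\| .
\end{equation}
By a change of variables, the same is true if the spheres are perturbed by $O(\eps)$.

The next lemma is the many-bubble form of the pressure inequality in~\cite{IKO}. If the test fields had to vanish on $\Sigma$, the pressure would only be determined up to a constant, and the bound would grow like $1/\eps$.

\begin{lemma}\label{Lp}
The orthogonal projection $\PP\colon L^2\to L^2_{\rm s}$ is uniformly bounded on $H^1$ and on $H^{-1}$. If $\ell\in H^{-1}$ vanishes on $H^1_{\rm s}$, then there is a unique $q\in L^2$ such that $\ell(\psi)=\int_\cO q\dv\psi$ for all $\psi\in H^1$, and $\|q\|\les\|\ell\|_{-1}$.
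\end{lemma}

\begin{proof}
Extend $\varphi\in H^1_0(\cO)$ by zero. Every ball of radius $3K$ contains a ball of radius $1/K$ on which $\varphi=0$. Summing Poincar\'e's inequality over a cover with bounded overlap, we get $\|\varphi\|\les\|\nabla\varphi\|$. With the local $H^2$ estimates, this shows that the inverse $\Delta_D^{-1}\colon L^2\to H^2$ of the Dirichlet Laplacian is uniformly bounded. Hence $\PP=I-\nabla\Delta_D^{-1}\dv$ is bounded on $H^1$, and by duality on $H^{-1}$. Finally, $\ell(\psi)=\ell(\nabla\Delta_D^{-1}\dv\psi)$, so $q$ is given by $\int qf=\ell(\nabla\Delta_D^{-1}f)$ for $f\in L^2$.
\end{proof}

We recall the local regularity for the Stokes system \cite{ADN,SS}. If $(v,q)\in H^1\times L^2$ is a weak solution in a collar, with $\dv v=0$, force $f$, and traction $g$ on $\Sigma_k$, then
\begin{equation}\label{adn}
\|v\|_{i+2}+\|q\|_{i+1}\les\|f\|_i+|g|_{i+1/2}+\|v\|_1+\|q\|,\qquad i=0,1,
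\end{equation}
where the left side is taken over the inner half of the collar and the right side over the whole collar. The analogous estimate holds in interior balls. Summing, and using Lemma~\ref{Lp} for the last term, we obtain for weak solutions in $\cO$
\begin{equation}\label{stokes}
\|v\|_{i+2}+\|q\|_{i+1}\les\|f\|_i+|g|_{i+1/2}+\|v\|_1,\qquad i=0,1 .
\end{equation}

We also need a divergence-free extension. Given a function $g$ on $\Sigma$, let $\langle g\rangle$ be its mean on each sphere. In each collar, let $\varphi$ be harmonic, with Neumann data $g-\langle g\rangle$ on $\Sigma_k$ and $0$ on the outer sphere. Let $\chi$ be a radial cutoff equal to $1$ near $\Sigma_k$ and to $0$ near the outer sphere. Since $\nabla\chi\cdot\nabla\varphi$ has mean zero, it is the divergence of an $H^1_0$ field in the collar, given by Bogovskii's operator~\cite[Section~III.3]{G}. Subtracting this field from $\chi\nabla\varphi$, we obtain $\mathcal Sg$ with
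\begin{equation}\label{ext}
\dv\mathcal Sg=0,\qquad\mathcal Sg\cdot\nu=g-\langle g\rangle,\qquad\|\mathcal Sg\|_i\les|g|_{i-1/2},\quad i=0,1 .
\end{equation}

Now consider, on $[0,\tau]$ with $\tau\le1$, the linear problem
\begin{equation}\label{lin}
\begin{aligned}
&\int_\cO(v_t\cdot\psi+2\mu\DD v:\DD\psi)+\sigma\int_\Sigma L\zeta\,\psi\cdot\nu=\ell(\psi):=\int_\cO(f\cdot\psi+F:\nabla\psi)+\int_\Sigma g\cdot\psi,\qquad\psi\in H^1_{\rm s},\\
&\dv v=0,\qquad\zeta_t=v\cdot\nu+d\ \text{ on }\Sigma,\qquad(v,\zeta)(0)=(v_0,\zeta_0).
\end{aligned}
\end{equation}
We use the norms
\begin{align*}
\|f\|_{\cK^{a,b}}&=\|f\|_{L^2H^a}+\|f\|_{CH^{a-1}}+\|f_t\|_{L^2H^b},\\
\|(v,\zeta)\|_\cX&=\|v\|_{\cK^{3,1}}+\|v_t\|_{\cK^{1,-1}}+\|\zeta\|_{L^2H^{7/2}\cap CH^3}+\|\zeta_t\|_{L^2H^{5/2}\cap CH^{3/2}}+\|\zeta_{tt}\|_{L^2H^{1/2}},
\end{align*}
and the space $\cY=\cK^{1,-1}\times\cK^{2,0}\times\cK^{2,1}\times\cK^{3,1}$ for $(f,F,g,d)$. Thus $g$ and $d$ are defined in $\cO$ and act through their traces.

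\begin{proposition}\label{Plin}
Let $(f,F,g,d)\in\cY$, $v_0\in H^2\cap H^1_{\rm s}$, and $\zeta_0\in H^3(\Sigma)$, with
\begin{equation}\label{comp}
\big(2\mu\DD v_0\,\nu-F(0)\nu+g(0)\big)_{\tan}=0 .
\end{equation}
Then \eqref{lin} has a unique solution in $\cX$. With $q$ the pressure given by Lemma~\ref{Lp}, we have, uniformly in $\tau$,
\[
\|(v,\zeta)\|_\cX+\|q\|_{L^2H^2\cap CH^1}\les\|v_0\|_2+|\zeta_0|_3+\|(f,F,g,d)\|_\cY .
\]
\end{proposition}

\begin{proof}
\emph{Weak solutions.} Assume first only that $\ell\in L^2H^{-1}$, $d\in L^2H^{1/2}(\Sigma)$, $v_0\in L^2_{\rm s}$, and $\zeta_0\in H^1$. Testing with $v$ gives
\[
\frac12\frac{d}{dt}\big(\|v\|^2+\sigma|\zeta|_1^2\big)+2\mu\|\DD v\|^2\le\|\ell\|_{-1}\|v\|_1+\sigma|\zeta|_{3/2}|d|_{1/2} .
\]
As in the equipartition estimates of \cite{IKLT,IKO}, we also test with a field at the level of the displacement, namely $\psi=\mathcal SL^{1/2}\zeta$. By \eqref{ext}, $\|\psi\|\les|\zeta|_{1/2}$, $\|\psi\|_1\les|\zeta|_{3/2}$, and $\|\psi_t\|\les\|v\|_1+|d|_{1/2}$. Hence
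\[
\frac d{dt}\int_\cO v\cdot\psi+\frac\sigma2|\zeta|_{3/2}^2\le C\big(\|v\|_1^2+|\zeta|_0^2+\|\ell\|_{-1}^2+|d|_{1/2}^2\big).
\]
Add a small multiple of this inequality to the previous one. By \eqref{korn} and Gronwall's lemma, $v$ is bounded in $CL^2\cap L^2H^1$ and $\zeta$ in $CH^1\cap L^2H^{3/2}$. The equations then bound $\zeta_t$ in $L^2H^{1/2}$ and, since $\int v\cdot\psi=\int v\cdot\PP\psi$, also $v_t$ in $L^2H^{-1}$. For existence, project the equation for $\zeta$ onto finitely many spherical harmonics, solve by the Galerkin method, and pass to the limit using these bounds. The energy inequality is valid in this class and gives uniqueness.

\emph{Time regularity.} At $t=0$, integrate by parts in the terms of \eqref{lin} which contain $\nabla\psi$. By \eqref{comp}, the boundary terms add up to $\int_\Sigma\varphi\,\psi\cdot\nu$ with $\varphi\in H^{1/2}$. This equals $-\int_\cO\nabla\varphi\cdot\psi$ for any $H^1$ extension of $\varphi$. Thus the equation at $t=0$ defines a value $v_1\in L^2_{\rm s}$ for $v_t(0)$, which is bounded by the data. Take the weak solution with right sides $(\ell_t,d_t)$ and initial value $(v_1,v_0\cdot\nu+d(0))$. Its time integral, added to $(v_0,\zeta_0)$, solves \eqref{lin}. This bounds $v_t$ in $\cK^{1,-1}$ and $\zeta_{tt}$ in $L^2H^{1/2}$. Lemma~\ref{Lp} then bounds $q$ in $L^2L^2$.

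\emph{Space regularity.} For $\varphi\in H^{-1/2}(\Sigma_k)$, let $Z\varphi$ solve $2\mu\int\DD Z\varphi:\DD\psi=\int_{\Sigma_k}\varphi\,\psi\cdot\nu$ in the space of divergence-free $H^1$ fields in the collar which vanish on the outer sphere. The $H^1$ norm of $Z\varphi$ and the $L^2$ norm of its pressure are bounded by $C|\varphi|_{-1/2}$. The operator $\mathcal T\varphi=Z\varphi\cdot\nu$ commutes with rotations, so it acts on the spherical harmonics of degree $l$ as a scalar $\vartheta_l$, with $\vartheta_0=0$. By the trace and Korn inequalities and \eqref{ext},
\[
\int_{\Sigma_k}\varphi\,\mathcal T\varphi=2\mu\|\DD Z\varphi\|^2\sim|\varphi-\langle\varphi\rangle|_{-1/2}^2 ,
\]
and thus $\vartheta_l\sim1/l$ for $l\ge1$. In each collar, $\hat v=v+\sigma ZL\zeta$ solves the Stokes system with force $f-\dv F-v_t$, and its traction involves only $g$ and $F\nu$. Summing \eqref{adn} over $k$, and using the bounds already obtained, we control $\hat v|_\Sigma$ in $L^2H^{5/2}$. Now
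\[
\zeta_t+\sigma\mathcal TL\zeta=\hat v\cdot\nu+d ,
\]
and the eigenvalues of $\mathcal TL$ are comparable to $l$. Solving for each spherical harmonic bounds $\zeta$ in $L^2H^{7/2}\cap CH^3$. The remaining bounds follow from \eqref{stokes} and from $\zeta_t=v\cdot\nu+d$.
\end{proof}

\section{The approximate solution}\label{Sapp}
In this section we carry out Step~1.

\begin{proposition}\label{Papp}
Let $T<T^*$. For small $\eps$, there are smooth functions $U,P,W,\Pi$ on $[0,T/\eps]\times\TT_\eps$ and surfaces $\Gamma_k^a(t)=\{x_k(t)+r_k^a(t,\omega)\omega\}$, with exterior $\Omega^a(t)$, which have the following properties. Here $D=\p_t+U\cdot\nabla$.
\begin{itemize}
\item[(A1)] $r^a_k=R_k(t)+O(\eps)$, where $R_k=\cR_j(\bar p(\eps t,\eps x_k))$, and the balls $B(x_k,R_k)$ are $K$-regular for a fixed $K$. Also, $\dot x_k=W(t,x_k)+O(\eps)$ and $|\eps x_k-X(\eps t,\eps\lambda)|\les\eps$.
\item[(A2)] The derivatives of order $i$ of $(W,\Pi)$ are $O(\eps^i)$, and $(W,\Pi)=(\bar u,\bar p)(\eps t,\eps x)+O(\eps)$. Moreover, $(U,P)=(W,\Pi)+O(\eps)$ and $D(U-W)=O(\eps^2)$.
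\item[(A3)] In the $\eps^{1/2}$-neighborhood of $\Omega^a(t)$, we have $\dv U=0$, and the momentum equation in \eqref{NS} holds up to $O(\eps^\infty)$. The surfaces $\Gamma^a_k$ are transported by $U$, and \eqref{BC} holds on them up to $O(\eps^\infty)$.
\item[(A4)] There is a compatible field $u_0=U(0)+O(\eps^\infty)$ on $\Omega^a(0)$.
\end{itemize}
The initial surfaces may be replaced by any others which differ from them by $O(\eps^\infty)$.
\end{proposition}

We start with the linear cell problem. Let $Y$ and $S_j$ be as in Section~\ref{Smodel}.

\begin{lemma}\label{Lcell}
Consider smooth data such that the $f^4_j$ are tangential and $\int_Yf^2+\sum_j\int_{S_j}f^3_j=0$. With $\sT_0=2\mu\DD_z\sv-\sq I$ and $e_1=0$, the problem
\begin{gather*}
-\dv_z\sT_0=f^1,\quad\dv_z\sv=f^2\quad\text{in }Y,\qquad(\sv-e_j)\cdot n=f^3_j,\quad(\sT_0n)_{\tan}=f_j^4\quad\text{on }S_j,\\
\int_{S_j}(n\cdot\sT_0n)n=f_j^6\quad(j\ge2),\qquad\int_Y\sq=0
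\end{gather*}
has a unique smooth solution $(\sv,\sq,e_2,\dots,e_m)$. It depends smoothly on the data, the lattice, and the balls.
\end{lemma}

\begin{proof}
Subtracting the gradient of a solution of a Neumann problem, we may assume that $f^2=0$ and $f_j^3=0$. Consider the divergence-free $\psi\in H^1(Y)$ such that $\psi\cdot n=e_j(\psi)\cdot n$ on $S_j$, for some constant vectors $e_j(\psi)$ with $e_1(\psi)=0$. On this space the problem reads
\[
2\mu\int_Y\DD\sv:\DD\psi=\int_Yf^1\cdot\psi-\sum_j\int_{S_j}f^4_j\cdot\psi-\sum_{j\ge2}f_j^6\cdot e_j(\psi).
\]
If $\DD\psi=0$, then $\psi$ is a periodic rigid motion, hence a constant, and it vanishes because it is tangent to $S_1$. The form is therefore coercive by Korn's inequality, and the Lax-Milgram lemma applies. Smoothness is the regularity for the Stokes system with slip conditions \cite{SS,ADN}. Smooth dependence follows by mapping nearby cells onto a fixed one and using the implicit function theorem.
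\end{proof}

\begin{proof}[Proof of Proposition~\ref{Papp}]
Until the last part of the proof, we use the units of \eqref{sys}.

\emph{The ansatz.} A profile $\sZ=(A,\Pi,b_j,r_j,\sv,\sq)$ consists of diffeomorphisms $A(t,\cdot)$ with $A-x$ periodic, and smooth functions $\Pi(t,x)$, $b_j(t,x)$ with $b_1=0$, $r_j(t,x,\omega)$, and $(\sv,\sq)(t,x,\theta)$. The last two are defined for all $\theta\in\TT^3$. Put $W=-(\nabla A)^{-1}A_t$, $D_W=\p_t+W\cdot\nabla_x$, and
\begin{equation}\label{ansatz}
U=W+\eps\sv(t,x,A/\eps),\qquad P=\Pi+\eps\sq(t,x,A/\eps).
\end{equation}
Let $S_j(t,x)$ be the surface parametrized by $z_j=b_j+r_j\omega$, with curvature $H_j$ and enclosed volume $V_j$. The bubble $(\lambda,j)$ is bounded by $x+\eps S_j(t,x)$, where $A(t,x)=\eps\lambda$. This point $x$ moves with velocity $W$. At $x+\eps z$, the phase $A/\eps$ equals $\int_0^1\nabla A(x+s\eps z)z\,ds$ modulo $\ZZ^3$. Using this expression for the phase, we regard the errors in the boundary conditions as functions of $(t,x,\omega)$, for all $x\in\TT^3$.

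Let $\cF^1$ and $\cF^2$ be the errors in the momentum and divergence equations, as functions of $(t,x,\theta)$. Let $\eps\cF^3_j$, $\eps\cF_j^4$, and $\mathcal G_j$ be the errors in the kinematic, tangential stress, and normal stress conditions. We identify tangent fields on $S_j$ with one-forms on $\mathbb S^2$ by means of $z_j$. We split the last error into
\[
\cF^5_j=\pi_*\mathcal G_j,\qquad\cF_j^6=\eps^{-1}\int_{S_j}\mathcal G_jn,
\]
where $\pi_*$ removes the spherical harmonics of degree one. Since $D_WA=0$ and $\int_{S_j}n=\int_{S_j}H_jn=0$, all the $\cF^i$ are smooth up to $\eps=0$. With $z=(\nabla A)^{-1}\theta$ and $\sT=2\mu(\DD_z\sv+\DD W)-\sq I$, their values at $\eps=0$ are
\begin{equation}\label{F0}
\begin{aligned}
\cF^1&=D_WW+\nabla\Pi-\dv_z\sT,&\cF^2&=\dv W+\dv_z\sv,\\
\cF^3_j&=(\sv+z_j\cdot\nabla W-D_Wz_j)\cdot n,&\cF_j^4&=(\sT n)_{\tan},\\
\cF_j^5&=\pi_*\big(G_j(V_j)-\sigma H_j-\Pi\big),\qquad&\cF_j^6&=\int_{S_j}(n\cdot\sT n)n-V_j\nabla\Pi .
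\end{aligned}
\end{equation}
Let $N=\det\nabla A$ and $V=\sum V_j$, and let $Y$ be the part of the period cell outside the $S_j$. Then $|Y|=1/N-V$. For every profile, the divergence theorem shows that the expressions \eqref{F0} satisfy
\begin{align}
\int_Y\cF^2+\sum_j\int_{S_j}\cF^3_j&=\frac{\dv W}N-D_WV,\label{id1}\\
\int_Y\cF^1-\sum_j\Big(\int_{S_j}\cF_j^4+\cF_j^6\Big)&=\frac{(1-NV)D_WW+\nabla\Pi}N .\label{id2}
\end{align}

\emph{The leading order.} Take $A=\bar A$, $\Pi=\bar p$, and $r_j=\cR_j(\bar p)$. Then $W=\bar u$ and $\cF^5_j=0$, and the right sides of \eqref{id1}--\eqref{id2} vanish by \eqref{euler}--\eqref{mass}. By \eqref{id1}, the problem \eqref{cell} satisfies the flux condition of Lemma~\ref{Lcell}. Thus $e_j$ is a smooth function of $(t,x,b)$, as claimed in Section~\ref{Smodel}. Let $b_j,\sv,\sq$ be as in that section, with $\sv$ and $\sq$ extended smoothly into the balls. Then $\cF^1,\cF^2$ vanish on $\overline Y$, and $\cF^3_j$, $\cF_j^4$, and $\cF^6_2,\dots,\cF^6_m$ vanish. By \eqref{id2}, so does $\cF^6_1$. Denote this profile by $\sZ_0$, and let $Y_0(t,x)$ be its liquid cell in the variable~$\theta$.

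\emph{The higher orders.} Substitute $\sZ\sim\sum\eps^i\sZ_i$. The coefficient of $\eps^i$ in $\cF$ is $\cF'\sZ_i$ plus a smooth function determined by $\sZ_0,\dots,\sZ_{i-1}$, where $\cF'$ is the linearization of \eqref{F0} at $\sZ_0$. It thus suffices to solve $\cF'\delta\sZ=(f^1,\dots,f^6)$ for arbitrary smooth data with $\pi_*f^5_j=f^5_j$, where the first two equations are imposed on $\overline{Y_0}$.

The fifth equation reads
\[
G_j'(V_j)\,\delta V_j+\sigma\cR_j^{-2}(\Delta_{\mathbb S^2}+2)\delta r_j-\delta\Pi=f_j^5 .
\]
It determines the harmonics of $\delta r_j$ of degree at least two, and we set those of degree one to zero. Its mean is equivalent to $\delta V_j=\cV_j'(\bar p)(\delta\Pi+\langle f_j^5\rangle)$.

Next, we linearize \eqref{id1}--\eqref{id2}. The variations of the domains do not contribute, since the integrands vanish at $\sZ_0$. We replace $\cF'\delta\sZ$ by the data on the left sides and append the linearized equation for $N$. This gives a system of the form
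\[
-N\cV'(\bar p)D_t\delta\Pi+\dv\delta W=\cdots,\qquad\rho D_t\delta W+\nabla\delta\Pi=\cdots,\qquad D_t\delta N+N\dv\delta W=\cdots,
\]
where the dots stand for known functions and terms of order zero. It is symmetric hyperbolic in $\delta\Pi$, $\delta W$, and $\delta N+N^2\cV'(\bar p)\delta\Pi$, so it has a smooth solution on $[0,T]$ with zero initial value. Define $\delta A$ by $D_t\delta A+\delta W\cdot\nabla\bar A=0$ and $\delta A(0)=0$. The resulting variation of $\det\nabla A$ solves the same transport equation as $\delta N$, and thus equals $\delta N$. We have now found $\delta A$, $\delta\Pi$, and $\delta r_j$.

Apart from the equation for $\cF^6_1$, what remains is the problem of Lemma~\ref{Lcell} for $(\delta\sv,\delta\sq,D_t\delta b_j)$. Its data depend affinely on the value $\delta b(t,x)$. By the linearization of \eqref{id1}, the flux condition holds whatever this value is. Hence we obtain a linear ordinary differential equation for $\delta b$, which we solve with zero initial value. We extend the corresponding $\delta\sv$ and $\delta\sq$ smoothly to all $\theta$. The equation for $\cF^6_1$ follows from the linearization of~\eqref{id2}.

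By Borel's lemma, there is a profile, smooth in $\eps$, with Taylor coefficients $\sZ_i$. For this profile, $\cF^3,\dots,\cF^6$ are $O(\eps^\infty)$. So is $\mathcal G_j$, because the map $a\mapsto\int_{S_j}(a\cdot\omega)n$ is uniformly invertible on $\RR^3$. The functions $\cF^1,\cF^2$ vanish to infinite order on $\{\eps=0,\ \theta\in\overline{Y_0}\}$, so they are $O(\eps^\infty)$ for $\theta$ within distance $C\eps^{1/2}$ of $Y_0$.

\emph{The corrections.} We return to the units of \eqref{NS}. The properties (A1) and (A2) follow from \eqref{sep}, \eqref{ansatz}, and $D_WA=0$. All the equations hold up to $O(\eps^\infty)$, and those in the liquid do so in its $3\eps^{1/2}$-neighborhood. We make three changes of size $O(\eps^\infty)$.

First, multiply $\dv U$ by a cutoff supported in this neighborhood and equal to $1$ in the $2\eps^{1/2}$-neighborhood. Make the mean of the product zero by adding a bump function near the center of one bubble, solve Poisson's equation on $\TT_\eps$, and subtract the gradient of the solution from $U$. These operations lose only powers of $\eps$.

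Second, replace the surfaces by the images of the initial ones under the flow of $U$. The old surfaces are transported exactly by a field of the form $U+O(\eps^\infty)$. Since $\nabla U=O(\eps)$ and $t\le T/\eps$, Gronwall's lemma shows that both flows and their inverses have bounded derivatives and that the flows differ by $O(\eps^\infty)$. This proves (A3), and also the last assertion of the proposition.

Third, let $s$ be the signed distance to $\Gamma_k^a(0)$, and let $y$ be a field supported near this surface. Then $w=\curl(s^2y/2)$ satisfies $2\DD w\,n=n\times y$ on the surface. A suitable $y=O(\eps^\infty)$ thus removes the tangential stress of $U(0)$, which gives (A4).
\end{proof}

\section{Short-time estimates}\label{Sloc}
Here we carry out Step~2. Recall the notation \eqref{defN}.

\begin{proposition}\label{Ploc}
There are $\tau,C>0$ such that the following holds for each $M\ge1$ and all sufficiently small $\eps$. Given compatible data at a time $t_0\le T/\eps-\tau$ with $\cN(t_0)\le\eps^M$, there is a unique strong solution on $[t_0,t_0+\tau]$, and
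\begin{equation}\label{loc1}
\sup_{[t_0,t_0+\tau]}\big(\cN^2+\|p-P\|_{1}^2\big)+\int_{t_0}^{t_0+\tau}\big(\|u-U\|_3^2+\|p-P\|_2^2\big)\le C\eps^{2M} .
\end{equation}
The solution is compatible at every time, and for some $t_1\in[t_0+\tau/2,t_0+\tau]$,
\begin{equation}\label{loc2}
\cN(t_1)\le\tfrac12\eps^M+C\cN_0(t_1).
\end{equation}
\end{proposition}

\begin{proof}
Shift time so that $t_0=0$. Let $\cO$ be the complement of the balls $B(x_k(0),R_k)$, where $R_k=R_k(0)$.

\emph{The change of variables.} Define $\zeta$ on $\Sigma_k$ by $r_k^3=(r_k^a)^3+3R_k^2\zeta$. Then the volumes of the true and approximate bubbles differ by $\int_{\Sigma_k}\zeta$. Let $\bar\zeta$ be the image of $\zeta$ under a linear extension operator into the collars which is bounded from $H^{i-1/2}(\Sigma)$ to $H^i(\cO)$ for $1\le i\le4$. Let $\Xi$ consist of $\bar\zeta$, $\nabla\bar\zeta$, and the extension of $\langle\zeta\rangle$. For $z=(v,\zeta)$ we have
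\begin{equation}\label{Xi}
\|\Xi\|_{\cK^{3,2}}+\|\Xi_t\|_{CH^1}+\|\bar\zeta_t\|_{\cK^{3,1}}\les\|z\|_\cX .
\end{equation}
In the $k$-th collar, let $\omega$ be the direction of $x-x_k(0)$, let $\chi$ be the cutoff from Section~\ref{Spre}, and set
\[
\Phi(t,x)=x+\chi(x)\Big(x_k(t)-x_k(0)+\big((r_k^a(t,\omega)^3+3R_k^2\bar\zeta)^{1/3}-R_k\big)\omega\Big).
\]
Elsewhere, put $\Phi=x$. If $\eps$, $\tau$, and $\|\Xi\|_{CH^2}$ are small, then $\Phi(t)$ is a diffeomorphism from $\cO$ onto $\Omega(t)$. Let $J=\det\nabla\Phi$ and $\sM=J^{-1}\nabla\Phi$. Following Beale~\cite{Be}, we write $w=u-U$ as
\[
w\circ\Phi=\sM v,\qquad\text{and we set}\qquad q=(p-P)\circ\Phi .
\]
This transformation preserves the divergence-free condition and the flux through the boundary.

Denote by $\mathsf e$ the error of $(U,P)$ in the momentum equation, cut off away from the liquid so that it is $O(\eps^\infty)$ everywhere. The solution we construct has $|r_k-r_k^a|\les\eps$, so (A3) applies on $\Omega(t)$. The momentum equation and \eqref{BC} then amount to
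\begin{equation}\label{weq}
\int_{\Omega(t)}\Big(\big(w_t+(U+w)\cdot\nabla w+w\cdot\nabla U+\mathsf e\big)\cdot\varphi+2\mu\DD w:\DD\varphi-(p-P)\dv\varphi\Big)+\sum_k\int_{\Gamma_k(t)}\mathbf t\cdot\varphi=0
\end{equation}
for all $\varphi\in H^1$, where $\mathbf t=(\sigma H-G_k(|B_k|)+P)n-2\mu\DD U\,n$. The kinematic condition is
\begin{equation}\label{kin}
r_k^2\p_tr_k=R_k^2\,v\cdot\nu+\big(U(x_k+r_k\omega)-\dot x_k\big)\cdot\big(r_k^2\omega-r_k\nabla_{\mathbb S^2}r_k\big),
\end{equation}
and $r_k^a$ satisfies \eqref{kin} with $v=0$.

\emph{The structure of the equations.} We write $c$ for any smooth function of $(t,x,\Xi)$, defined for small $\Xi$, which is uniformly bounded together with each of its derivatives. We write $c^\circ$ if in addition $c(0,x,0)=O(\eps)$. For example, $J-1$ and $\sM-I$ are of the type $c^\circ$. We have
\[
(\nabla w)\circ\Phi=\nabla v+c^\circ\nabla v+c^\circ v+c\,v\nabla\Xi,\qquad w_t\circ\Phi=\p_t(\sM v)-\big((\nabla w)\circ\Phi\big)\Phi_t,\qquad\Phi_t=c+c\bar\zeta_t .
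\]
Take $\varphi\circ\Phi=\sM\psi$ in \eqref{weq}. Then \eqref{weq}--\eqref{kin} become \eqref{lin}, with the pressure $q$ and with
\begin{equation}\label{rhs}
\begin{aligned}
f&=c^\circ v_t+cv+c\nabla v+f_2+f_\infty,\qquad&F&=c^\circ\nabla v+c^\circ v+c\,v\nabla\Xi,\\
g&=c^\circ\nabla\Xi+c\,\Xi+g_\infty,&d&=c^\circ\Xi .
\end{aligned}
\end{equation}
Here $f_\infty$ and $g_\infty$ are $O(\eps^\infty)$ functions of $(t,x,\Xi)$. Each term of $f_2$ is a product of some $c$ and at least two factors from the lists $\{v,\bar\zeta_t\}$ and $\{\nabla v,\nabla\Xi,\nabla\bar\zeta_t\}$, with at most two from the second list. For $g$, we used that $H$ is affine in the second derivatives of $\zeta$, that its principal part at $t=0$, $\Xi=0$ is $-\Delta_\Sigma\zeta$ up to $O(\eps)$ coefficients, and that $\mathbf t=O(\eps^\infty)$ when $\zeta=0$. For $d$, we used that $U-\dot x_k=O(\eps)$ near the $k$-th bubble.

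\emph{The nonlinear estimates.} Functions in $H^2$ are multipliers on $H^i$ for $-1\le i\le2$. Also, $\|ab\|_3\les\|a\|_2\|b\|_3+\|a\|_3\|b\|_2$, $\|ab\|\les\|a\|_1\|b\|_1$, and $\|ab\|_{-1}\les\|a\|\,\|b\|_1$. It follows that, uniformly in $\tau$,
\[
\cK^{3,1}\cdot\cK^{2,0}\subset\cK^{2,0},\qquad\cK^{2,0}\cdot\cK^{2,0}\subset\cK^{1,-1},
\]
and that $\cK^{3,2}$ acts by multiplication on each of the four factors of $\cY$. On these spaces, multiplication by $t$ has norm at most $C\tau^{1/2}$. By the chain rule, $\|c(\Xi)-c(\Xi')\|_{\cK^{3,2}}\les\|\Xi-\Xi'\|_{\cK^{3,2}}$ for small arguments. Hence multiplication by $c$ is bounded, and multiplication by $c^\circ$ has norm at most $C(\eps+\tau^{1/2}+\|\Xi\|_{\cK^{3,2}})$.

It remains to treat the linear terms without a small coefficient. Integrating by parts and using the trace inequality, we get $\|\nabla v_t\|_{-1}\les\|v_t\|^{1/2}\|v_t\|_1^{1/2}$. With \eqref{Xi} and H\"older's inequality in time, this gives
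\[
\|v\|_{\cK^{1,-1}}+\|\nabla v\|_{\cK^{1,-1}}+\|\Xi\|_{\cK^{2,1}}\les\|v(0)\|_2+|\zeta(0)|_3+\tau^{1/4}\|z\|_\cX .
\]
Note that $\cN\sim\|v\|_2+|\zeta|_3$ and $\cN_0\sim\|v\|+|\zeta|_0$. Denote the right sides \eqref{rhs} by $\mathcal M(z)$. For small $z,z'\in\cX$ with the given initial value, we have shown that
\begin{equation}\label{contr}
\begin{aligned}
\|\mathcal M(z)\|_\cY&\les\eps^M+(\eps+\tau^{1/4}+\|z\|_\cX)\|z\|_\cX,\\
\|\mathcal M(z)-\mathcal M(z')\|_\cY&\les(\eps+\tau^{1/4}+\|z\|_\cX+\|z'\|_\cX)\|z-z'\|_\cX .
\end{aligned}
\end{equation}

\emph{Existence.} The vector in \eqref{comp} depends only on the initial value. It is a multiple of $\sM^T(2\mu\DD w\,n-\mathbf t)$. As the data are compatible, $2\mu\DD w\,n-\mathbf t$ is parallel to $n$. Since $\sM^Tn$ is parallel to $\nu$, the condition \eqref{comp} holds.

Consider the set of $z\in\cX$ with the given initial value and $\|z\|_\cX\le C_1\eps^M$. It is nonempty for a large constant $C_1$. To see this, apply Proposition~\ref{Plin} with $f,g,d=0$ and with $F$ the heat flow of an extension of $2\mu\DD v_0$. By Proposition~\ref{Plin} and \eqref{contr}, the map which sends $z$ to the solution of \eqref{lin} with the right side $\mathcal M(z)$ is a contraction of this set, provided $C_1$ is large and $\tau,\eps$ are small. Its fixed point is a strong solution satisfying \eqref{loc1}. The solution is compatible at all times by continuity.

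\emph{Uniqueness.} Another strong solution has small $\|\Xi\|_{\cK^{3,2}}$ on a short interval, and it has all the regularity required in $\cX$, except possibly $v_t\in\cK^{1,-1}$. The equation shows that $v_t+\PP((J\sM^T\sM-I)v_t)\in\cK^{1,-1}$. The operator $\PP(J\sM^T\sM-I)$ is a contraction on both $L^2H^1$ and $\cK^{1,-1}$, so $v_t\in\cK^{1,-1}$. The values $v_t(0)$ and $\zeta_t(0)$ are determined by the data, and thus the $\cX$ norm is small on a short interval. For as long as it is small, the two solutions agree by \eqref{contr}. By continuity, they agree on $[0,\tau]$.

Finally, the bound in $\cX$ provides $t_1\in[\tau/2,\tau]$ with $\|v(t_1)\|_3+|\zeta(t_1)|_{7/2}\les\tau^{-1/2}\eps^M$. By interpolation, $\cN\le\delta(\|v\|_3+|\zeta|_{7/2})+C_\delta\cN_0$ for every $\delta>0$, and \eqref{loc2} follows.
\end{proof}

\section{The long-time energy estimate}\label{Slong}
We now turn to Step~3.

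\begin{proposition}\label{Plong}
Let $M\ge10$. Consider a strong solution on $[0,t_*]\subset[0,T/\eps]$ such that $\Omega(0)=\Omega^a(0)$, $u(0)=U(0)+O(\eps^\infty)$, and
\begin{equation}\label{boot}
\sup_{[0,t_*]}\cN\les\eps^M,\qquad\int_0^{t_*}\big(\|u-U\|_3^2+\|p-P\|_2^2\big)\les\eps^{2M-1} .
\end{equation}
If $\eps$ is sufficiently small, then $\cN_0\les\eps^{M+1/2}$ on $[0,t_*]$, uniformly in $t_*$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The displacement}
As in \cite{FR}, we compare the two flows through the displacement of the particles. Let $\Theta=\mathrm{id}+\xi\colon\Omega^a(t)\to\Omega(t)$ be the inverse of the flow of $U$ followed by the flow of $u$. Then $\xi(0)=0$, $\det\nabla\Theta=1$, and
\[
\dot\xi:=D\xi=u\circ\Theta-U .
\]
The norms of $\xi$ and of the fields derived from it are taken on $\Omega^a(t)$, and $|\cdot|_s$ now denotes the norm in $H^s(\Gamma_k^a(t))$. Set
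\[
q=(p-\Pi)\circ\Theta-(P-\Pi),\qquad\Lambda=\|\xi\|_{C^1}+\|\dot\xi\|_{C^1}+\|q\|_{L^\infty} .
\]
Since $\nabla U=O(\eps)$, we have $\|\dot\xi\|_{C^1}\les\|u-U\|_3(1+\|\xi\|_{C^1})+\eps\|\xi\|_{C^1}$. Also, $D\nabla\xi=\nabla\dot\xi-\nabla\xi\nabla U$ and $|q|\les\|p-P\|_2+\eps|\xi|$. Thus \eqref{boot} and Gronwall's lemma give
\begin{equation}\label{crude}
\|\xi\|_{C^1}\les\eps^{M-1},\qquad\int_0^{t_*}\Lambda^2\les\eps^{2M-3} .
\end{equation}

For a small field $\xi\in C^1(\Gamma^a_k)$, let $B$ be the region enclosed by $(\mathrm{id}+\xi)\Gamma_k^a$, and define the potential energy
\[
\mathcal P_k(\xi)=\sigma|\p B|-\int_1^{|B|}G_k(V)\,dV+\int_B\Pi .
\]
This is a smooth function on a neighborhood of zero in $C^1$, with uniformly bounded derivatives, and
\begin{equation}\label{P1}
\mathcal P_k'(\xi)\psi=\int_{\p B}\big(\sigma H-G_k(|B|)+\Pi\big)\,n\cdot\big(\psi\circ(\mathrm{id}+\xi)^{-1}\big) .
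\end{equation}
Let $\cB_k=\mathcal P_k''(0)$, which is a symmetric bilinear form. Testing \eqref{NS}--\eqref{BC} with $\psi\circ\Theta^{-1}$, where $\psi\in C^1$, we obtain
\[
\int_{\Omega^a}\Big(\big(DU+D\dot\xi+\nabla\Pi\circ\Theta\big)\cdot\psi+\mathbb S\,(\nabla\Theta)^{-T}:\nabla\psi\Big)+\sum_k\mathcal P_k'(\xi)\psi=0,
\]
where $\mathbb S=2\mu\operatorname{sym}\big((\nabla U+\nabla\dot\xi)(\nabla\Theta)^{-1}\big)-(P-\Pi+q)I$. By (A3), the same identity with $\xi$ and $q$ replaced by zero holds up to $O(\eps^\infty)\|\psi\|_{C^1}$. We subtract the two and use $\nabla^2\Pi=O(\eps^2)$, $\nabla U=O(\eps)$, and $P-\Pi=O(\eps)$. Since the volume and the number of bubbles are of order $\eps^{-3}$, we get
\begin{equation}\label{weak}
\begin{aligned}
&\Big|\int_{\Omega^a}\big(D\dot\xi\cdot\psi+2\mu\DD\dot\xi:\DD\psi-q\dv\psi\big)+\sum_k\cB_k(\xi,\psi)\Big|\\
&\qquad\les\eps^2\|\xi\|\,\|\psi\|+\eps\|\nabla\xi\|\,\|\nabla\psi\|+\big(\eps^{-3}\|\xi\|_{C^1}\Lambda+\eps^{3M}\big)\|\psi\|_{C^1} .
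\end{aligned}
\end{equation}

We separate the translation of each bubble from its deformation. Define $a_k(t)\in\RR^3$, $\xi_k$, and $h_k$ by
\begin{equation}\label{orth}
\xi_k=\xi-a_k,\qquad h_k=\xi_k\cdot n,\qquad\int_{\Gamma_k^a}h_kn=0 .
\end{equation}
This is possible since $\int_{\Gamma^a_k}n\otimes n$ is uniformly positive definite. Our energy is
\[
E=\|\dot\xi\|^2+\sum_k|h_k|_1^2+\eps^2\|\xi\|^2+\eps\|\nabla\xi\|^2 .
\]
A weighted term like the last one also appears in the energy of~\cite{IKO}. We call a quantity \emph{admissible} if its absolute value is at most a constant times
\begin{equation}\label{adm}
\eps E+\eps^{1/2}E^{1/2}\|\nabla\dot\xi\|+\eps^{-3}\|\xi\|_{C^1}\Lambda^2+\eps^{3M}\Lambda ,
\end{equation}
and we write $\simeq$ for equality up to admissible terms.

\subsection{The test function}
The linear map $\xi\mapsto a_k$ reproduces constants, so $\sum|\xi_k|_{1/2}^2\les\|\nabla\xi\|^2$. As $\dv U=0$, we have $D(n\,dS)=-(\nabla U)^Tn\,dS$. Therefore
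\begin{equation}\label{Dh}
D(h_k\,dS)=\psi_k\cdot n\,dS,\qquad\text{where }\ \psi_k=\dot\xi-\dot a_k-\xi_k\cdot\nabla U .
\end{equation}
Differentiating the last condition in \eqref{orth} and using $Dn=O(\eps)$, we get $\big|\int_{\Gamma_k^a}((\dot\xi-\dot a_k)\cdot n)n\big|\les\eps|\xi_k|_0$. Consequently,
\begin{equation}\label{ak}
\sum_k\big(|\dot a_k|^2+\eps^2|a_k|^2\big)\les E+\|\nabla\dot\xi\|^2,\qquad\sum_k|\psi_k|_{1/2}^2\les\|\nabla\dot\xi\|^2+\eps E .
\end{equation}

At $t=0$, choose a nonnegative partition of unity $\chi_k=O(1)$ such that $\chi_k=1$ near $\Gamma_k^a$ and $\chi_k$ is supported within a bounded distance of $x_k$. Extend it to later times by $D\chi_k=0$. These properties persist, because the flow of $U$ and its inverse have bounded derivatives. Put
\[
\bar\xi=\sum_k\chi_ka_k,\qquad\widehat W=\sum_k\chi_k\big(W(t,x_k)+(x-x_k)\cdot\nabla W(t,x_k)\big),\qquad\widetilde U=U-\widehat W .
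\]
Near each bubble, $\bar\xi$ is constant and $\widehat W$ is affine. Applying Poincar\'e's inequality to the extension of $\xi$ on balls of bounded radius, we get $\|\xi-\bar\xi\|_1+\|\nabla\bar\xi\|_1\les\|\nabla\xi\|$. By (A2), $\widehat W=W+O(\eps^2)$, and thus
\begin{equation}\label{sizes}
\widetilde U,\ \nabla U,\ \nabla\widehat W=O(\eps),\qquad\nabla^2\widehat W,\ D\widetilde U,\ D\nabla U,\ D\nabla\widehat W=O(\eps^2).
\end{equation}
The test function is
\begin{equation}\label{psi}
\psi=\dot\xi-\xi\cdot\nabla U+\curl(\widetilde U\times\bar\xi).
\end{equation}
Clearly $\|\psi\|_{C^1}\les\Lambda$. We need three further properties.

First, $\dv\psi=\dv\dot\xi-\tr(\nabla U\nabla\xi)$. The condition $\dv u=0$ reads $\tr((\nabla U+\nabla\dot\xi)(\nabla\Theta)^{-1})=0$, so $|\dv\psi|\les\|\xi\|_{C^1}\Lambda$. Hence the pressure term in \eqref{weak} is admissible.

Second, expanding the curl gives $\psi=\dot\xi+\beta$, where
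\begin{equation}\label{beta}
\beta=-(\xi-\bar\xi)\cdot\nabla U-\bar\xi\cdot\nabla\widehat W+\bar\xi\dv\widehat W+\widetilde U\dv\bar\xi-\widetilde U\cdot\nabla\bar\xi .
\end{equation}
By \eqref{ak}, \eqref{sizes}, and $D\bar\xi=\sum\chi_k\dot a_k$,
\begin{equation}\label{beta2}
\|\beta\|\les\eps\|\xi\|_1,\qquad\|\nabla\beta\|\les\eps\|\nabla\xi\|+\eps^2\|\xi\|\les\eps^{1/2}E^{1/2},\qquad\|D\beta\|\les\eps\big(E^{1/2}+\|\nabla\dot\xi\|\big).
\end{equation}
Thus the right side of \eqref{weak} is admissible, and so are $\int\dot\xi\cdot D\beta$ and $\int\DD\dot\xi:\DD\beta$. We arrive at
\begin{equation}\label{en1}
\frac d{dt}\Big(\frac12\|\dot\xi\|^2+\int_{\Omega^a}\dot\xi\cdot\beta\Big)+2\mu\|\DD\dot\xi\|^2+\sum_k\cB_k(\xi,\psi)\simeq0 .
\end{equation}

Third, \eqref{beta} shows that $\psi=\psi_k+y_k$ on $\Gamma_k^a$, where $y_k=\dot a_k-a_k\cdot\nabla\widehat W+a_k\dv\widehat W$ is a \emph{constant} vector. By \eqref{ak}, $\sum|y_k|^2\les E+\|\nabla\dot\xi\|^2$.

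\begin{remark}\label{Rem}
The two simpler choices of $\psi$ do not suffice. If $\psi=\dot\xi$, then $\dv\psi$ has size $\eps\nabla\xi$, and the pressure term is of order $\eps^{1/2}E$. If the curl in \eqref{psi} is omitted, then $\nabla\psi$ contains $\xi\cdot\nabla^2U$, which contributes $E^{1/2}\|\nabla\dot\xi\|$. Neither term is admissible. The curl removes the effect of translating the fine structure of $U$, and it changes neither the divergence nor the total flux through any bubble.
\end{remark}

\subsection{The boundary terms}
We split
\[
\cB_k(\xi,\psi)=\cB_k(\xi_k,\psi_k)+\cB_k(a_k,\psi_k)+\cB_k(a_k,y_k)+\cB_k(y_k,\xi_k).
\]
Area and volume are invariant under translations. Hence \eqref{P1} gives $\cB_k(a,\varphi)=\int_{\Gamma^a_k}(a\cdot\nabla\Pi)\,\varphi\cdot n$ for every constant vector $a$. It follows that $|\cB_k(y_k,\xi_k)|\les\eps|y_k|\,|h_k|_0$ and, by the divergence theorem, $|\cB_k(a_k,y_k)|\les\eps^2|a_k|\,|y_k|$. Both sums over $k$ are admissible. By \eqref{Dh} and the bound $|D(a_k\cdot\nabla\Pi)|\les\eps|\dot a_k|+\eps^2|a_k|$, we also have
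\begin{equation}\label{en2}
\sum_k\cB_k(a_k,\psi_k)\simeq\frac d{dt}\sum_k\int_{\Gamma_k^a}(a_k\cdot\nabla\Pi)h_k .
\end{equation}

For the first term, we differentiate \eqref{P1} in the direction $\xi_k$. With $\mathrm{II}$ the second fundamental form, the variation of $H$ is $-\Delta_\Gamma h_k-|\mathrm{II}|^2h_k+\xi_k\cdot\nabla_\Gamma H$, and that of $n\,dS$ is $(n\dv_\Gamma\xi_k-(\nabla_\Gamma\xi_k)^Tn)\,dS$. Therefore
\begin{align*}
\cB_k(\xi_k,\psi_k)&=\cQ_k(h_k,\psi_k\cdot n)+\int_{\Gamma_k^a}\xi_k\cdot(\sigma\nabla_\Gamma H+\nabla\Pi)\,\psi_k\cdot n\\
&\quad+\int_{\Gamma_k^a}(\sigma H-G_k+\Pi)\,\psi_k\cdot\big(n\dv_\Gamma\xi_k-(\nabla_\Gamma\xi_k)^Tn\big),
\end{align*}
where $G_k$ and $G_k'$ are evaluated at the volume enclosed by $\Gamma_k^a$, and
\[
\cQ_k(h,g)=\sigma\int_{\Gamma^a_k}\big(\nabla_\Gamma h\cdot\nabla_\Gamma g-|\mathrm{II}|^2hg\big)-G_k'\int_{\Gamma_k^a}h\int_{\Gamma_k^a}g .
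\]
The formula extends from smooth to $C^1$ fields by density. By (A1)--(A2), the functions $\nabla_\Gamma H$, $\nabla\Pi$, and $\sigma H-G_k+\Pi$ are $O(\eps)$. Since tangential derivatives map $H^{1/2}$ to $H^{-1/2}$, the last two integrals are bounded by $C\eps|\xi_k|_{1/2}|\psi_k|_{1/2}$. Their sum over $k$ is admissible by~\eqref{ak}.

Next, \eqref{Dh} gives $\psi_k\cdot n=Dh_k+h_k\dv_\Gamma U$. The metric, the second fundamental form, and the enclosed volume change at the rate $O(\eps)$ along the flow of $U$. Thus
\begin{equation}\label{en3}
\sum_k\cB_k(\xi_k,\psi_k)\simeq\frac12\frac d{dt}\sum_k\cQ_k(h_k,h_k).
\end{equation}

On the sphere of radius $R=R_k$, the form $\cQ_k$ is diagonal in the spherical harmonics. Its eigenvalue in degree $l\geq1$ is $\sigma(l-1)(l+2)/R^2$. In degree zero, it is
\[
-\frac{2\sigma}{R^2}-4\pi R^2G_j'=-\frac{4\pi R^2}{\cV_j'(\bar p)}>0 .
\]
Since $\Gamma_k^a$ is an $O(\eps)$ perturbation of this sphere, \eqref{orth} shows that the part of $h_k$ of degree one is bounded by $C\eps|h_k|_0$. Hence
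\begin{equation}\label{coer}
\cQ_k(h_k,h_k)\sim|h_k|_1^2 .
\end{equation}

\subsection{Proof of Proposition~\ref{Plong}}
Define
\[
\widetilde E=\frac12\|\dot\xi\|^2+\int_{\Omega^a}\dot\xi\cdot\beta+\sum_k\Big(\frac12\cQ_k(h_k,h_k)+\int_{\Gamma_k^a}(a_k\cdot\nabla\Pi)h_k\Big)+C_0\eps^2\|\xi\|^2+\eps\|\nabla\xi\|^2 .
\]
The two cross terms are bounded by $C\eps\|\xi\|_1(\|\dot\xi\|^2+\sum|h_k|_0^2)^{1/2}$. By \eqref{coer}, we thus have $\widetilde E\sim E$ if $C_0$ is large and $\eps$ is small. The time derivatives of the last two terms in $\widetilde E$ are admissible. Therefore \eqref{en1}--\eqref{en3} give
\[
\frac{d}{dt}\widetilde E+2\mu\|\DD\dot\xi\|^2\simeq0 .
\]
We absorb $\|\nabla\dot\xi\|$ in \eqref{adm} using \eqref{korn} and Young's inequality, and obtain
\[
\frac d{dt}\widetilde E\le C\eps\widetilde E+C\eps^{-3}\|\xi\|_{C^1}\Lambda^2+C\eps^{3M}\Lambda .
\]
As $E(0)\les\eps^{3M}$ and $\eps t_*\le T$, Gronwall's lemma and \eqref{crude} yield $E\les\eps^{3M-7}$.

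Finally, $(u-U)\circ\Theta=\dot\xi+U-U\circ\Theta$. Also, for $x\in\Gamma_k^a$, the difference $r_k-r_k^a$ in the direction of $\Theta(x)-x_k$ is bounded by $C|\xi(x)|$. By the trace inequality,
\[
\cN_0^2\les\|\dot\xi\|^2+\|\xi\|_1^2\les\eps^{-2}E\les\eps^{3M-9}\le\eps^{2M+1},
\]
where we used $M\ge10$. \qed

\section{An iteration argument}\label{Siter}

\begin{proof}[Proof of Theorem~\ref{T}]
Fix $M\ge10$ and $T'\in(T,T^*)$, and apply the preceding sections with $T'$ in place of $T$. Take the initial data from (A4), or any smooth compatible data which differ from them by $O(\eps^\infty)$. By the last assertion of Proposition~\ref{Papp}, we may assume that $\Omega(0)=\Omega^a(0)$.

Suppose that the solution has been constructed up to a time $t_i\le T/\eps$, where $0=t_0<\dots<t_i$, the gaps lie in $[\tau/2,\tau]$, and $\cN\le\eps^M$ at each of these times. This is true for $i=0$. Proposition~\ref{Ploc} extends the solution to $t_i+\tau$, and \eqref{loc1} holds on each of the intervals starting at $t_0,\dots,t_i$. There are at most $C/\eps$ such intervals, so \eqref{boot} holds on $[0,t_i+\tau]$, with constants independent of $i$. By Proposition~\ref{Plong} and \eqref{loc2}, there is $t_{i+1}\in[t_i+\tau/2,t_i+\tau]$ such that
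\[
\cN(t_{i+1})\le\tfrac12\eps^M+C\eps^{M+1/2}\le\eps^M,
\]
provided $\eps$ is small, independently of $i$. By induction, there is a unique strong solution on $[0,T/\eps]$, and
\[
\sup_{[0,T/\eps]}\big(\cN+\|p-P\|_1\big)\les\eps^M .
\]

We now pass to the units of \eqref{sys}. The bounds \eqref{T1} and \eqref{T2} follow from the Sobolev inequality and (A1)--(A2). By \eqref{T2}, with errors bounded by $C\eps\|\phi\|_{W^{1,\infty}}$,
\[
\sum_k\int_{B_k(t)}\phi\approx\eps^3\sum_\lambda\big(\phi\,\cV(\bar p)\big)(X(t,\eps\lambda))\approx\int_{\TT^3}\phi\,\cV(\bar p)\det\nabla\bar A=\int_{\TT^3}(1-\rho)\phi .
\]
This is \eqref{T3}, and the theorem is proven.
\end{proof}

\end{document}
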